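\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\H}{\mathcal{H}}
\newcommand{\Leb}{\mathcal{L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\inte}{int}
\newcommand{\id}{{\rm id}}

\begin{document}
\title[Stationary varifolds for anisotropic energies]{Existence of stationary integral varifolds for anisotropic energies in every codimension}
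\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a closed $n$-manifold $M$, an integer $0<d<n$, and a $C^1$ integrand $F$ on the tangent $d$-planes of $M$ which satisfies the atomic condition, we construct by min-max a nonzero integral $d$-varifold that is stationary for $F$. This extends Almgren's existence theorem from the area to anisotropic energies, in all dimensions and codimensions.
\end{abstract}
\maketitle

\section{Introduction}

Closed minimal varieties are found either by {\em minimization} or, when there is no topology to hold a minimizer in place, by {\em min-max}. Minimization has long been known to work when the area is replaced with an elliptic integrand. Min-max has been much harder to extend, because it leans on the monotonicity formula.

We shall solve here the min-max existence problem for anisotropic energies in arbitrary codimension, under the condition on the integrand for which Allard's rectifiability theorem holds.

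For the area, the existence of a stationary integral varifold of each dimension is due to Almgren \cite{Alm}; see also Pitts \cite{Pitts}.

Allard \cite{All83} proposed to extend the min-max theory of hypersurfaces to elliptic integrands. This was achieved, together with a regularity theory, by De Philippis and De Rosa \cite{DD} when $n=3$, and by De Philippis, De Rosa and Li \cite{DDL} for all $n$. When $1<d<n-1$ we know of no earlier general existence theorem, even for integrands close to the area.

We first give the definitions needed for the statement, and come back to the background afterwards. Let $M$ be a smooth closed connected Riemannian manifold of dimension $n$, let $0<d<n$, and let $G(M)$ be the bundle of unoriented tangent $d$-planes. An {\em integrand} is a $C^1$ function $F:G(M)\to(0,+\infty)$. We extend it to simple $d$-vectors by $F(x,t\xi_S)=|t|F(x,S)$, where $\xi_S$ is a unit $d$-vector spanning $S$.

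A {\em varifold} is a Radon measure $V$ on $G(M)$. We denote by $\|V\|$ and $\mu_V$ the projections to $M$ of $V$ and of $FV$, so that $\mu_V(M)$ is the energy of $V$. The varifold is {\em rectifiable} if it is given by a $d$-rectifiable set, its tangent planes and a multiplicity, and {\em integral} if the multiplicity takes integer values. For a vector field $X$ with flow $\varphi_t$, we put
\[
\dv_FX(x,S)=\frac{d}{dt}\Big|_{t=0}\log F\big(\varphi_t(x),\Lambda^dD\varphi_t(x)\xi_S\big).
\]
We say that $V$ is {\em stationary} for $F$ in an open set $U$ if $\int F\dv_FX\,dV=0$ for all smooth $X$ with compact support in $U$. In a chart,
\begin{equation}\label{div}
\dv_FX(x,S)=\partial_x\log F(x,S)\cdot X(x)+\tr\big(DX(x)P_{x,S}\big),
\end{equation}
where $P_{x,S}$ is a linear projection of $T_xM$ onto $S$ that does not depend on the chart. For the area it is the orthogonal projection.

\begin{definition}[\cite{DDG}]
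The integrand $F$ satisfies the {\em atomic condition} if, for every $x\in M$ and every probability measure $\omega$ on the $d$-planes of $T_xM$, the map $\int P_{x,S}\,d\omega(S)$ has rank at least $d$, with equality only when $\omega$ is a Dirac mass.
\end{definition}

\begin{theorem}\label{main}
Suppose that $F$ satisfies the atomic condition. Then there is a nonzero integral $d$-varifold $V$ which is stationary for $F$ in $M$. Moreover $\H^d(\spt\|V\|)<+\infty$, and the multiplicity of $V$ is at least $1$ at $\H^d$-almost every point of $\spt\|V\|$.
\end{theorem}

In fact every positive and finite min-max value is the energy of such a varifold; see Theorem~\ref{minmax}. We claim no further regularity.

The atomic condition was introduced by De Philippis, De Rosa and Ghiraldin \cite{DDG}. They proved that it implies Allard's rectifiability theorem, and is necessary for it when $F$ does not depend on $x$. For $d=1$ and $d=n-1$ it amounts to strict convexity. For all $d$ and $n$ it holds in a $C^2$ neighborhood of the area \cite{DT}, and it implies Almgren's ellipticity \cite{DK}. We do not treat integrands that are merely elliptic.

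The difficulty is to keep the mass from spreading out. A stationary varifold may well be diffuse, like a translation invariant varifold on a flat torus. For the area, diffuse limits of stationary integral varifolds are excluded by the monotonicity formula, which is essentially special to the area \cite{All74}. A Michael--Simon inequality would be a substitute. De Philippis and Pigati \cite{DP} proved one for surfaces in $\R^3$ and integrands close to the area. Further inequalities of this kind have been announced recently, including one for surfaces in every codimension; we know them only through the bibliography of \cite{Gau}. We shall not need any such inequality.

Our proof rests on two ideas. The first is taken from Fang's solution of the Reifenberg Plateau problem \cite{Fang}, which builds on Feuvrier \cite{Feu} and David and Semmes \cite{DS}. One works with compact sets, without multiplicities, and replaces a given sequence with one that cannot be improved by projecting onto polyhedral grids. Lower Ahlfors regularity then comes from comparison, and no monotonicity is involved. We do this locally, inside a min-max scheme (Theorem~\ref{local}). The flattening and puncturing argument there is adapted from Fang's proof of lower semicontinuity, and we apply it to limit measures as in \cite{DDG2}.

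This gives a lower bound only below a scale that we do not control. The second idea, Proposition~\ref{uniform}, is that for stationary integral varifolds any lower Ahlfors bound improves itself to a universal one.

The outline of the min-max argument (tightening, the choice of disjoint balls, replacements in annuli) is that of Almgren and Pitts. We prove what we need for families of compact sets, which avoids the discretization and interpolation theorems for currents.

\section{Existence of stationary varifolds under the atomic condition}

From now on $F$ satisfies the atomic condition. We write $B(x,r)$ for an open ball and $K^r$ for the closed $r$-neighborhood of $K$. Convergence of measures is weak convergence. The lower density of $V$ at $x$ is $\liminf_{r\to0}r^{-d}\|V\|(B(x,r))$. An integrand on $\R^n$ is {\em constant} if it does not depend on $x$; we then write $P_S$ for $P_{x,S}$.

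We shall use the following two results. The second is Allard's strong constancy lemma.

\begin{theorem}[\cite{DDG}]\label{rect}
Let $V$ be stationary in an open set $U$ for an integrand that satisfies the atomic condition. If its lower density is positive $\|V\|$-almost everywhere in $U$, then $V$ is rectifiable in $U$.
\end{theorem}

\begin{lemma}[\cite{All86}]\label{const}
Let $u_j$ be nonnegative measures on an open ball $D\subset\R^d$ that converge to $\theta\Leb^d$, with $\theta$ constant. Suppose that $|\int\dv Y\,du_j|\le\ep_j\|Y\|_{C^1}$ for all $Y\in C^1_c(D,\R^d)$, where $\ep_j\to0$. Then $u_j\to\theta\Leb^d$ in total variation on compact subsets of $D$.
\end{lemma}

For a fixed integrand, the first half of the next lemma is due to De Rosa \cite{DR}, after Allard \cite{All86}, and we follow their method.

\begin{lemma}\label{limit}
Let $F_j\to F_\infty$ in $C^1_{loc}$ be integrands on an open subset of $\R^n$, where $F_\infty$ satisfies the atomic condition. Let $V_j$ be integral and stationary for $F_j$. Suppose that $a_jV_j\to V$, where $a_j>0$ and $V$ has positive lower density $\|V\|$-almost everywhere. If $a_j=1$ for all $j$, then $V$ is integral. If $a_j\to+\infty$, then $V=0$.
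\end{lemma}

\begin{proof}
The limit is stationary for $F_\infty$, hence rectifiable. At $\|V\|$-almost every point its blow-ups converge to a plane $T$ with some multiplicity $\theta\in(0,+\infty)$. It is enough to show that $\dist(\theta,a_j\mathbb Z)\to0$ along a subsequence. After a diagonal blow-up, we may assume that $V$ is this plane and that $F_\infty$ is constant.

Let $\pi=P_T$, let $D$ be the unit ball of $T$, and let $\chi(z)=\chi_0(z-\pi z)$, where $\chi_0:\ker\pi\to[0,1]$ is a smooth cutoff equal to $1$ near $0$. Denote by $J_S\pi$ the Jacobian of $\pi|_S$, and by $u_j$ the image on $D$ of $a_j\chi\,J_S\pi\,V_j$ under $\pi$.

We test the stationarity of $a_jV_j$ with $\chi\cdot(Y\circ\pi)$, where $Y\in C_c^1(D,T)$. The terms of \eqref{div} that contain $\partial_xF_j$ or $D\chi$ contribute $o(1)\|Y\|_{C^0}$. The continuous function
\[
S\mapsto F_\infty(S)\,\pi P_S|_T-F_\infty(T)\,J_S\pi\;\id_T
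\]
vanishes at $T$, so it tends to $0$ in $L^1(a_jV_j)$ over bounded sets. Hence the remaining term is $F_\infty(T)\int\dv Y\,du_j+o(1)\|Y\|_{C^1}$. By Lemma~\ref{const}, $u_j\to\theta\Leb^d$ locally in total variation.

The part of $u_j$ that comes from $\{0<\chi<1\}$ has mass tending to $0$. By the area formula, the part that comes from $\{\chi=1\}$ has a density with values in $a_j\mathbb Z$. The claim follows.
\end{proof}

\begin{definition}
A varifold $V$ is {\em locally lower regular} in $U$ if for each compact set $K\subset U$ there is $c>0$, which may depend on $V$ and $K$, such that $\|V\|(B(z,\rho))\ge c\rho^d$ whenever $z\in\spt\|V\|$, $\rho\le1$ and $B(z,\rho)\subset K$.
\end{definition}

\begin{proposition}\label{uniform}
There is $c_0>0$, depending only on $M$ and $F$, with the following property. If $V$ is integral, stationary and locally lower regular in $B(x,r)$, with $x\in\spt\|V\|$ and $r\le c_0$, then $\|V\|(B(x,r))\ge c_0r^d$.
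\end{proposition}

\begin{proof}
Suppose that $V_j$ and $B(x_j,r_j)$ give a counterexample for $c_0=1/j$. Let $\ep_j$ be the infimum of $\rho^{-d}\|V_j\|(B(z,\rho))$ over the balls $B(z,\rho)\subset B(x_j,r_j/2)$ centered on $\spt\|V_j\|$. Then $\ep_j\le2^d/j$, and $\ep_j>0$ by local lower regularity.

Choose one of these balls for which the ratio is at most $2\ep_j$, and identify it with the unit ball of $\R^n$ by rescaled normal coordinates. Along a subsequence, the rescaled integrands converge in $C^1$ to a constant integrand $F(x_\infty,\cdot)$. The rescaled varifolds, multiplied by $a_j=1/\ep_j$, have bounded mass. They give mass at least $c\rho^d$ to each ball of radius $\rho$ that is centered on their support and contained in the unit ball, with $c>0$ independent of $j$. So a subsequence converges to a nonzero varifold with positive lower density on its support. This contradicts Lemma~\ref{limit}.
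\end{proof}

Next we define an energy for arbitrary sets. The following linear fact will ensure that it has the right value on planes.

\begin{lemma}\label{proj}
Let $F$ be constant, and let $T$ be a $d$-plane. There is a linear projection $\pi$ onto $T$ such that $F(\Lambda^d\pi\,\xi)\le F(\xi)$ for all simple $d$-vectors $\xi$.
\end{lemma}

\begin{proof}
The linear maps $L$ with $L|_T=\id$ and $F\circ\Lambda^dL\le F$ form a closed semigroup $\Sigma$. It is bounded, as we see by applying $\Lambda^dL$ to the products of a vector with $d-1$ vectors of a basis of $T$. Let $e\in\Sigma$ be an idempotent of least rank, and suppose that its image $H$ is larger than $T$.

For a $d$-plane $S\subset H$, the nonnegative function $F-F\circ\Lambda^de$ vanishes at $\xi_S$. Differentiating along $\Lambda^d(\id+tN)\xi_S$, we get $\tr(NP_S)=\tr(eNP_S)$ for every linear map $N$.

A point in the relative interior of the convex hull of $\{P_S: S\subset H\}$ is the barycenter of a measure which is not a Dirac mass. By the atomic condition, it does not lie in the linear space of maps with image in $T$. By separation, there is $N$ with $N|_T=0$ and $\tr(NP_S)\ge0$ for all $S\subset H$, with strict inequality for some $S_0\subset H$. By the previous paragraph we may replace $N$ with $eNe$.

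Put $L_t=\exp(-tN)e$. Then $F(\Lambda^dL_t\xi)$ is nonincreasing in $t$, so $L_t\in\Sigma$ for $t\ge0$. The closure of $\{L_t:t\ge1\}$ is a compact semigroup, and therefore contains an idempotent $e'$. Its image lies in $H$, and $F(\Lambda^de'\xi_{S_0})<F(\xi_{S_0})$. Thus $e'$ is not the identity on $H$, and its rank is smaller than that of $e$. This contradiction shows that $H=T$.
\end{proof}

Fix $s=d+\frac12$. For a bounded convex set $A\subset T_xM$, let $\zeta_x(A)$ be the supremum of $\Leb^d(\ell(A))$ over the linear maps $\ell:T_xM\to\R^d$ such that $|\Lambda^d\ell\,\xi|\le F(x,\xi)$ for all simple $\xi$. For $\lambda\ge1$ and $E\subset M$, we set
\[
\Phi_\lambda(E)=\inf\Big\{\sum_i\big(\zeta_{x_i}(A_i)+\lambda(\diam A_i)^s\big)\ :\ E\subset\bigcup_i\exp_{x_i}(A_i)\Big\},
\]
where the $A_i\subset T_{x_i}M$ are countably many bounded convex sets containing $0$. This is an outer measure, nondecreasing in $\lambda$, modeled on Carath\'eodory's measure \cite[2.10.4]{Fed}. For a sequence of sets we put
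\[
\Phi[E_j]=\sup_\lambda\ \limsup_{j\to\infty}\Phi_\lambda(E_j).
\]
The same definitions apply in $\R^n$ with a constant integrand. We also let $\Psi_\lambda(E)$ be the infimum of $\sum_i(\delta_i^d+\lambda\delta_i^s)$ over the coverings of $E$ by arbitrary sets of diameters $\delta_i$. Finally, for a map $\varphi$ between spaces with integrands $F$ and $F'$, we put
\[
J_\varphi(x)=\max_S\frac{F'(\varphi(x),\Lambda^dD\varphi(x)\xi_S)}{F(x,S)}.
\]

\begin{lemma}\label{content}
\begin{enumerate}
\item We have $C^{-1}\Psi_\lambda\le\Phi_\lambda\le C\Psi_\lambda$, with $C$ independent of $\lambda$. Hence $\Phi_\lambda\le C\H^d$, and $\Phi[f_j(E_j)]\le CL^d\Phi[E_j]$ for $L$-Lipschitz maps $f_j$.
\item If the $E_j$ lie in a compact set $K$, $\Phi[E_j]<+\infty$, and $\varphi_j\to\varphi$ in $C^2$ near $K$, then $\Phi[\varphi_j(E_j)]\le(\max_KJ_\varphi)\,\Phi[E_j]$.
\item If $F$ is constant and $\sigma$ is a $d$-cube parallel to $T$, then $\Phi_\lambda(\sigma)=F(T)\H^d(\sigma)$.
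\end{enumerate}
\end{lemma}

\begin{proof}
Each $\ell$ in the definition of $\zeta_x$ is an orthogonal projection onto a $d$-plane, followed by a map with Jacobian at most $\max F$. Conversely, every such composition with Jacobian $\min F$ is allowed. So $\zeta_x(A)$ is comparable to $a_1\cdots a_d$, where $a_1\ge a_2\ge\cdots$ are the semi-axes of the John ellipsoid of $A$. Also, by Steiner's formula,
\begin{equation}\label{steiner}
\zeta_x(A^h)\le\zeta_x(A)+Ch(\diam A+h)^{d-1}.
\end{equation}

(1) The set $A$ is covered by $Ca_1\cdots a_d/a_d^d$ sets of diameter $a_d$, or is $\H^d$-null if $a_d=0$. This gives $\Psi_\lambda\le C\Phi_\lambda$. (In $M$, a set $A$ of diameter larger than $1$ already costs $\lambda\ge C^{-1}\Psi_\lambda(M)$.) For the other inequality, enclose each set of a covering in a ball.

(2) Take $\lambda'$ much larger than $\lambda$, and a nearly optimal covering for $\Phi_{\lambda'}(E_j)$ by sets that meet $K$. For $j$ large the diameters $\delta_i$ satisfy $\sum\delta_i^s\le C/\lambda'$. Now $\varphi_j(\exp_{x_i}A_i)$ lies in the exponential image of the $C\delta_i^2$-neighborhood of $D\varphi_j(x_i)A_i$. By the definition of $\zeta$ and \eqref{steiner}, this neighborhood contributes at most $J_{\varphi_j}(x_i)\zeta_{x_i}(A_i)+C\lambda\delta_i^s$ to $\Phi_\lambda$. We sum, let $j\to\infty$, and then let $\lambda'\to\infty$.

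(3) For the upper bound, cut $\sigma$ into small cubes. For the lower bound, take for $\ell$ the projection of Lemma~\ref{proj}, followed by a map $T\to\R^d$ with Jacobian $F(T)$.
\end{proof}

\begin{definition}
A finite measure $\mu$ on $M$ {\em $\lambda$-dominates} a set $E$ if $\Phi_\lambda(E\cap K)\le\mu(K^{1/\lambda})+1/\lambda$ for all closed sets $K$. We write $(E_j)\prec\mu$ if $\Phi[E_j\cap K]\le\mu(K)$ for all closed sets $K$.
\end{definition}

The first condition is convex in $\mu$, and becomes stronger as $\lambda$ grows. For a diffeomorphism $\varphi$ of $M$, we denote by $\varphi_*\mu$ the image of $J_\varphi\mu$ under $\varphi$.

\begin{lemma}\label{dom}
\begin{enumerate}
\item Let $\mu_j\to\mu$, $\beta\in\R$, and $U\subset M$, possibly empty. Then $\Phi[E_j\cap K]\le\mu(K)+\beta$ for all closed $K\supset U$ if and only if, for each $\lambda$ and all large $j$,
\[
\Phi_\lambda(E_j\cap K)\le\mu_j(K^{1/\lambda})+\beta+1/\lambda\quad\text{for all closed }K\supset U.
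\]
\item Given $a_0$ and $\lambda$, there is $\lambda'$ with the following property. If $E$ is compact and $\Phi_{\lambda'}(E)<a\le a_0$, then some measure on $E^{1/\lambda}$ of mass less than $a$ $\lambda$-dominates an open neighborhood of $E$.
\item If $(E_j)\prec\mu$ and $\varphi_j\to\varphi$ in $C^2$ are diffeomorphisms, then $(\varphi_j(E_j))\prec\varphi_*\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The second condition gives $\limsup_j\Phi_\lambda(E_j\cap K)\le\mu(K^{1/\lambda'})+\beta+1/\lambda'$ for all $\lambda'\ge\lambda$, and hence the first. Suppose now that the second fails for some $\lambda$, infinitely many $j$, and sets $K_j$. We may assume that $K_j\to K$ in Hausdorff distance. With $r=1/(3\lambda)$, we have $K_j\subset K^r$ and $K^{2r}\subset K_j^{1/\lambda}$ for $j$ large. So $\liminf_j\mu_j(K_j^{1/\lambda})\ge\mu(K^r)$, and the first condition fails for $K^r$.

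(2) Take a covering of cost less than $a$ by sets that meet $E$. If $\lambda'\ge\lambda$ is large, the diameters are less than $1/\lambda$ and than the injectivity radius. By \eqref{steiner} we may assume that the sets are open, and then that there are finitely many. Put at each $x_i$ a mass equal to the cost of $A_i$. This measure $\lambda$-dominates the union of the covering.

(3) Let $K$ be closed and $\eta>0$. For $j$ large, $\varphi_j^{-1}(K)\subset\varphi^{-1}(K^\eta)$. Cut the latter set into finitely many closed pieces of diameter at most $\eta$, with $\mu$-null overlaps. Apply Lemma~\ref{content}(2) to each piece, sum, and let $\eta\to0$.
\end{proof}

We say that a measure $\mu$ is {\em stationary in $U$} if $\mu=\mu_V$ for some varifold $V$ which is stationary in $U$. Put $\dv_F^+X(x)=\max_S\dv_FX(x,S)$. If $\varphi_t$ is the flow of $X$, then
\begin{equation}\label{expand}
J_{\varphi_t}=1+t\dv_F^+X+o(t)\quad\text{as }t\to0^+,
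\end{equation}
uniformly on $M$ and for $X$ in a bounded subset of a finite dimensional space.

\begin{lemma}\label{stat}
The measure $\mu$ is stationary in $U$ if and only if $\int\dv_F^+X\,d\mu\ge0$ for all smooth $X$ with compact support in $U$.
\end{lemma}

\begin{proof}
The varifolds $V$ with $\mu_V=\mu$ form a compact convex set, on which the maximum of $\int F\dv_FX\,dV$ is $\int\dv^+_FX\,d\mu$. So the condition is necessary. If it holds, the minimax theorem gives a single $V$ with $\int F\dv_FX\,dV\ge0$ for all $X$. Replacing $X$ with $-X$, we see that $V$ is stationary.
\end{proof}

We shall need the Federer--Fleming projection \cite{FF} for $\Phi$. A {\em deformation of a cube} $Q$ is a continuous homotopy $\psi_t:Q\to Q$, $0\le t\le1$, that starts from the identity and fixes $\partial Q$.

\begin{lemma}\label{ff}
Give $\R^n$ a constant integrand. Cut $Q=[-1,1]^n$ into cubes of side $1/q$, and let $Q^{(m)}$ be the $m$-skeleton. Let $R_j'\subset R_j\subset Q$ be compact, with $\Phi[R_j]<a$ and $\Phi[R_j']<a'$. Then for $j$ large there are deformations $\psi^j$ of $Q$, which fix $Q^{(d)}$ and map each face into itself, such that $\psi_1^j(R_j)\subset\partial Q\cup Q^{(d)}$ and, for any choice of $t_j\in[0,1]$,
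\[
\Phi[\psi^j_{t_j}(R_j)]\le Ca,\qquad\Phi[\psi^j_{t_j}(R'_j)]\le Ca'.
\]
The constant $C$ does not depend on $q$.
\end{lemma}

\begin{proof}
It is enough to pass from $\partial Q\cup Q^{(m)}$ to $\partial Q\cup Q^{(m-1)}$, for $m=n,\dots,d+1$. Let $\lambda_j\to\infty$ slowly enough, and put $h(\delta)=\delta^d+\lambda_j\delta^s$. We can cover $R_j$ and $R'_j$ by sets whose diameters $\delta_i$ satisfy $\sum h(\delta_i)\le Ca$ and $\sum h(\delta_i)\le Ca'$ respectively. Thus $\sum\delta_i^s\to0$, and for $j$ large each set meets a bounded number of faces.

Let $\sigma\not\subset\partial Q$ be an $m$-face. In each covering set that meets $\sigma$, choose a point $z_i\in\sigma$. Let $p$ range over the concentric face of half the size. The radial projection from $p$ onto $\partial\sigma$ maps the part in $\sigma\setminus\{p\}$ of the $i$-th set to a set of diameter at most $C\delta_i/(q|z_i-p|)$. So do its convex combinations with the identity. This multiplies $h(\delta_i)$ by at most $C(q|z_i-p|)^{-s}$, whose mean in $p$ is bounded because $s<m$.

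By Chebyshev's inequality, for at least a third of the points $p$, both sums are multiplied by at most $C$. Since $\sum\delta_i^m\to0$, we can choose such a $p$ outside $R_j$. We make the projection continuous by changing it in a neighborhood of $p$ that misses $R_j$. We do this in every such $\sigma$, keep the identity on $\partial Q$, and extend to the other faces by coning from their centers. The linear homotopy from the identity to this map has the required properties.
\end{proof}

Suppose that a $d$-face $\sigma\not\subset\partial Q$ is not contained in the set obtained in this way. Then one more radial projection sends the part of the set that lies in $\sigma$ to $\partial\sigma$. We call this {\em puncturing} $\sigma$. If we puncture several faces one after the other, the moving set always lies in the union of the initial set, $Q^{(d-1)}$, and one $d$-face.

We now describe the local minimization problem. A {\em deformation in an open set} $U$ is a continuous homotopy $\varphi_t:M\to M$ with $\varphi_0=\id$, $\varphi_t=\id$ outside $U$, and $\varphi_t(U)\subset U$. A {\em pair} $(\E,\mu)$ consists of a sequence $\E=(E_j)$ of compact sets and a measure $\mu$ with $\E\prec\mu$.

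\begin{definition}
Let $b>0$. A pair $(\E',\nu)$ is a {\em $(U,b)$-competitor} for $(\E,\mu)$ if $\nu=\mu$ outside $\overline U$, $\nu(M)\le\mu(M)$, and, after passing to a subsequence of $\E$, we have $E'_j=\varphi_1^j(E_j)$ for deformations $\varphi^j$ in $U$ such that
\begin{equation}\label{barrier}
\Phi[\varphi^j_{t_j}(E_j)\cap K]\le\mu(K)+b\quad\text{for all closed }K\supset U\text{ and all }t_j\in[0,1].
\end{equation}
The {\em gain} $g(\E,\mu,U,b)$ is the supremum of $\mu(M)-\nu(M)$ over these competitors. A measure $\mu$ is {\em almost minimal in $U$} if there are pairs $(\E^l,\mu_l)$ and numbers $b_l>0$ such that $\mu_l\to\mu$ and $g(\E^l,\mu_l,U,b_l)\to0$.
\end{definition}

A $(U,b)$-competitor is also a $(U',b)$-competitor when $U\subset U'$. A competitor for a competitor is again a competitor, because $\nu(K)\le\mu(K)$ for closed $K\supset U$.

\begin{lemma}\label{comp}
Every pair has a $(U,b)$-competitor $(\E',\nu)$ of least mass, and then $g(\E',\nu,U,b)=0$. A measure which is almost minimal in $U$ is stationary in $U$.
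\end{lemma}

\begin{proof}
Take competitors whose measures $\nu_i$ converge to some $\nu$, with masses tending to the infimum. From the $i$-th competitor keep a single deformation, of index $j_i>j_{i-1}$. By Lemma~\ref{dom}(1), we can choose $j_i$ so large that $\nu_i$ $i$-dominates the deformed set, and that the second form of \eqref{barrier} holds with $\lambda=i$ for all $t$. By the same lemma, these deformations define a competitor with measure $\nu$. Its gain is zero by the remark above.

Now let $\mu_l\to\mu$, where $\mu$ is not stationary in $U$. By Lemma~\ref{stat} and \eqref{expand}, there are a flow $\varphi_t$ supported in $U$ and $c,\tau>0$ such that $(\varphi_t)_*\mu_l(M)\le\mu_l(M)-ct$ for $0\le t\le\tau$ and $l$ large. By Lemma~\ref{dom}(3), this flow gives a $(U,b)$-competitor for any pair $(\E,\mu_l)$ and any $b>0$. So all the gains are at least $c\tau$.
\end{proof}

\begin{theorem}\label{local}
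Suppose that $g(\E,\nu,U,b)=0$ for some $b>0$. Then $\nu=\mu_V$, where $V$ is stationary, locally lower regular, and rectifiable with multiplicity one in $U$.
\end{theorem}

\begin{proof}
By Lemma~\ref{comp}, $\nu=\mu_V$ with $V$ stationary in $U$. Let $Q\subset U$ be a closed cube in some chart, and let $\psi^j$ be deformations of $Q$ such that $\Phi[\psi^j_{t_j}(E_j\cap Q)]\le b$ for all $t_j$. We claim that
\begin{equation}\label{compare}
\nu(\inte Q)\le\Phi[\psi_1^j(E_j\cap Q)].
\end{equation}
Indeed, by Lemma~\ref{dom}(1) and (2), a subsequence satisfies $(\psi_1^j(E_j\cap Q))\prec\nu'$, for a measure $\nu'$ on $Q$ whose mass is at most the right-hand side. If \eqref{compare} failed, then $\nu|_{M\setminus\inte Q}+\nu'$ would be the measure of a competitor of smaller mass.

We first prove lower regularity. Let $x\in U\cap\spt\nu$, and let $Q_r$ be the cube $[-r,r]^n$ in normal coordinates at $x$. Suppose that $Q_r\subset U$, that $\nu(\partial Q_r)=0$, and that $r$ is small in terms of $M$, $F$ and $b$. Put $a=\nu(Q_r)$, and suppose that $C_1a\le r^d$, where $C_1$ is a large constant. Choose an integer $q$ such that
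\[
C_1a\le(r/q)^d\le2^dC_1a.
\]
After rescaling, we apply Lemma~\ref{ff} to $R_j=E_j\cap Q_r$ and $R'_j=R_j\setminus\inte Q_{r-r/q}$. By Lemma~\ref{content} and the choice of $C_1$, no $d$-face is contained in $\psi^j_1(R_j)$ for $j$ large. We puncture all the $d$-faces that are not contained in $\partial Q_r$.

Throughout these deformations $\Phi$ stays below $Ca\le b$. Since faces are preserved, the final set lies in the union of $\psi_1^j(R'_j)$ and the $(d-1)$-skeleton. So \eqref{compare} gives $a\le C\nu(Q_r\setminus\inte Q_{r-r/q})$. That is,
\[
\nu(\inte Q_{r-r/q})\le\kappa a,\qquad r/q\le Ca^{1/d},
\]
where $\kappa<1$ and $C$ depend only on $M$ and $F$. If $a\le\ep r^d$ with $\ep$ small, we can iterate. We get radii $r_0=r$ and $r_{i+1}\ge r_i-2C(\kappa^ia)^{1/d}$, all larger than $r/2$, with $\nu(\partial Q_{r_i})=0$ and $\nu(Q_{r_i})\le\kappa^ia$. Then $\nu(Q_{r/2})=0$, which is impossible. Hence $\nu(Q_r)>\ep r^d$. Thus $V$ is locally lower regular in $U$, and rectifiable there by Theorem~\ref{rect}.

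Now let $x\in U$ be a point where $V$ blows up to a plane $T$ with multiplicity $\theta>0$. Choose coordinates $z=(z',z'')\in\R^d\times\R^{n-d}$ on $T_xM$ so that $T=\{z''=0\}$, the projection of Lemma~\ref{proj} is $\pi(z)=(z',0)$, and $F(x,e_1\wedge\dots\wedge e_d)=1$. We use the constant integrand $F(x,\cdot)$ on $Q=[-1,1]^n$, and the chart $z\mapsto\exp_x(rz)$. Constants may now depend on $x$. Let $\widetilde E_j\subset Q$ correspond to $E_j$.

Fix a small $\eta>0$, and put $A=[-1+\eta,1-\eta]^d\times[-\eta,\eta]^{n-d}$. For $r$ small, Lemma~\ref{content}(2) gives
\[
\Phi[\widetilde E_j\setminus\inte A]\le C\eta,\qquad\Phi[\widetilde E_j\cap\pi^{-1}(\sigma)]\le\theta+\eta
\]
for each of the $2^d$ unit faces $\sigma\subset T\cap Q$. Let $\alpha(z)=(1-\dist(z,A)/\eta)_+$ and $f(z)=(z',(1-\alpha(z))z'')$. The map $f$ is $C$-Lipschitz, fixes $\partial Q$, and equals $\pi$ on $A$.

We first deform $\widetilde E_j$ linearly to $f(\widetilde E_j)$. Then we use the deformations of Lemma~\ref{ff} for $q=1$ and $R_j=f(\widetilde E_j\setminus\inte A)$. The resulting set is
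\[
\pi(\widetilde E_j\cap A)\cup\psi_1^j(R_j),\qquad\text{with }\Phi[\psi_1^j(R_j)]\le C\eta.
\]
In $M$, these deformations keep $\Phi$ below $Cr^d\le b$. For $r$ small, \eqref{compare} and Lemma~\ref{content} yield $2^d\theta\le2^d+C\eta$. Hence $\theta\le1$.

Suppose that $\theta<1$. Since $J_\pi\le1$, the part of the resulting set that lies in $\sigma$ has $\Phi\le\theta+C\eta<1$, while $\Phi_\lambda(\sigma)=1$. So for $j$ large we can puncture all these faces, and then \eqref{compare} gives $2^d\theta\le C\eta$. This is false for $\eta$ small. Therefore $\theta=1$.
\end{proof}

\begin{theorem}\label{integral}
Let $V$ be stationary, and suppose that $\mu=\mu_V$ is almost minimal in a ball $B$. Then $V$ is integral in $B$. Its lower density on $B\cap\spt\mu$ is bounded below by a positive constant that depends only on $M$ and $F$.
\end{theorem}

\begin{proof}
Take $(\E^l,\mu_l)$ and $b_l$ as in the definition. Fix $x\in B\cap\spt\mu$ and a small $r$, and put $U=B(x,4r)\setminus\overline{B(x,r)}$. Let $\nu_l$ be the measure of a $(U,b_l)$-competitor of least mass, and let $\nu$ be a limit of a subsequence of $(\nu_l)$. These are also $(B,b_l)$-competitors, so $\mu_l(M)-\nu_l(M)\to0$, and their own gains in $B$ tend to $0$. Thus $\nu=\mu$ outside $\overline U$, $\nu(M)=\mu(M)$, and $\nu$ is almost minimal in $B$. By Lemma~\ref{comp}, $\nu=\mu_{V_r}$ for some $V_r$ which is stationary in $B$.

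By Theorem~\ref{local}, Proposition~\ref{uniform} applies to each $\nu_l$ in $U$. Its constant does not depend on $b_l$, and so in the limit
\begin{equation}\label{lower}
\nu(B(z,\rho))\ge c\rho^d\quad\text{for }z\in\spt\nu\text{ and }B(z,\rho)\subset U.
\end{equation}
By Lemma~\ref{limit}, $\nu|_U$ comes from an integral varifold. By Theorem~\ref{rect}, $V_r$ is rectifiable in $U$. A rectifiable varifold $V'$ is determined by $\mu_{V'}$, so $V_r$ is integral in $U$.

The support of $\nu$ meets $B(x,3r)\setminus B(x,2r)$. Otherwise, take a field $X$ supported in $B(x,3r)$ and equal on $B(x,2r)$ to the position vector in normal coordinates. By \eqref{div}, $\dv_FX=d+O(r)>0$ on $B(x,2r)$. Since $\nu(B(x,r))=\mu(B(x,r))>0$, this contradicts the stationarity of $V_r$. Now \eqref{lower} gives
\[
\mu(B(x,5r))=\nu(B(x,5r))\ge cr^d.
\]
This proves the density bound. By Theorem~\ref{rect}, $V$ is rectifiable in $B$ and $V_r$ is rectifiable in $B\setminus\overline U$. In particular $V_r=V$ in $B\setminus\overline U$.

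Let $x$ now be a point where $V$ blows up to $V_T$, the plane $T$ with multiplicity $\theta$. We rescale $V_r$ by $1/r$ and let $r\to0$ along a subsequence. The limit $V_0$ is stationary in $\R^n$ for the constant integrand $F(x,\cdot)$, and equals $V_T$ outside $\overline{B(0,4)}$. It is integral in $\{1<|z|<4\}$, by \eqref{lower} and Lemma~\ref{limit}. Testing $V_0$ and $V_T$ with fields that are linear on $B(0,5)$, we get
\[
\int_{|z|<5}F(x,S)P_S\,dV_0(z,S)=\theta\,\H^d(T\cap B(0,5))\,F(x,T)P_T.
\]
By the atomic condition, $S=T$ for $V_0$-almost every $(z,S)$. Testing with fields parallel to $T$, we then see that $\|V_0\|$ is invariant under translations along $T$. Hence $V_0=V_T$, and $\theta$ is an integer.
\end{proof}

We come to the min-max. Let $I=[0,1]^k$. A {\em family} is a compact set $Z\subset I\times M$, and we denote its fibers by $Z_y\subset M$. A {\em deformation} of $Z$ is a family with fibers $h(1,y,Z_y)$, where $h:[0,1]\times I\times M\to M$ is continuous and $h(0,y,\cdot)=\id$. The {\em width} of $Z$ is
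\[
W(Z)=\sup_\lambda\ \inf_{Z'}\ \sup_{y\in I}\Phi_\lambda(Z'_y),
\]
where $Z'$ ranges over the deformations of $Z$.

\begin{theorem}\label{minmax}
Suppose that $0<W=W(Z)<+\infty$. Then there is a varifold $V$ as in Theorem~\ref{main}, with $\mu_V(M)=W$.
\end{theorem}

\begin{proof}
Call $x$ {\em exceptional} for $\mu$ if $\mu$ is not almost minimal in any ball centered at $x$. Let $\mathcal S$ be the set of stationary measures of mass $W$; it is compact by Lemma~\ref{stat}.

It is enough to find $\mu=\mu_V\in\mathcal S$, with $V$ stationary, that has finitely many exceptional points. Indeed, Theorem~\ref{integral} applies near every other point. Also $\mu$ has no atoms: if $\chi$ is a cutoff equal to $1$ near $0$, testing with $\chi(z/r)z$ in normal coordinates at $x$ and letting $r\to0$ gives $d\cdot\mu(\{x\})=0$. So $V$ is integral. The density bound gives $\H^d|_{\spt\mu}\le C\mu$ \cite[2.10.19]{Fed}, and the remaining assertions follow.

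Suppose then that each $\mu\in\mathcal S$ has at least $3^k$ exceptional points. By compactness, we find $\gamma>0$ and finitely many compact sets of measures $\N_\alpha$ with the following properties. The union $\N$ of their interiors contains $\mathcal S$. For each $\alpha$ there is a collection $\mathcal B_\alpha$ of $3^k$ balls of the same radius $r_\alpha$, with centers more than $12r_\alpha$ apart, such that
\begin{equation}\label{gain}
g(\E,\mu,B,b)\ge\gamma\quad\text{whenever }\mu\in\N_\alpha,\ \E\prec\mu,\ B\in\mathcal B_\alpha,\ b>0.
\end{equation}
(If $\mathcal S$ is empty, we take $\N=\emptyset$ and $\gamma=1$.)

We first define the tightening map on $\M=\{\mu:\mu(M)\le W\}$. Choose an open set $\N'\supset\mathcal S$ with closure in $\N$. The measures of mass $W$ outside $\N'$ form a compact set $\mathcal D$, and none of them is stationary. Since $\dv_F^+X$ is convex in $X$, Lemma~\ref{stat} and a finite partition of unity give a continuous map $\mu\mapsto X_\mu$, from $\M$ to a finite dimensional space of smooth fields, such that $\int\dv^+_FX_\mu\,d\mu\le-c<0$ on an open neighborhood $\mathcal D'$ of $\mathcal D$ in $\M$.

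Let $\varphi^\mu$ be the flow of $X_\mu$ at a small fixed time, and put $\Theta(\mu)=\varphi^\mu_*\mu$. The map $\Theta$ is continuous and as close to the identity as we like. So we may assume that all the $\Theta(\mu)$ have mass at most $W+\gamma/2$, that $\Theta(\M\cap\N')\subset\N$, and that $\Theta(\mu)$ has mass less than $W$ on the compact set $\M\setminus(\N'\cup\mathcal D')$. By \eqref{expand}, its mass is also less than $W$ on $\mathcal D'$. Since $\Theta(\M)\setminus\N$ is compact, there is $\beta\in(0,\gamma/4)$ such that
\begin{equation}\label{tight}
\mu\in\Theta(\M)\ \text{ and }\ \mu(M)\ge W-3\beta\quad\Longrightarrow\quad\mu\in\N.
\end{equation}

We claim that for each $\lambda'$ there are a deformation $Z'$ of $Z$ and a continuous map $y\mapsto\mu_y\in\Theta(\M)$ such that $\mu_y$ $\lambda'$-dominates an open neighborhood of $Z'_y$.

Let $\lambda''$ be large. By the definition of $W$ and Lemma~\ref{dom}(2), there is a deformation $Z''$ each of whose fibers has an open neighborhood that is $2\lambda''$-dominated by a measure of mass at most $W+1/(2\lambda'')$. After multiplication by a constant, this measure lies in $\M$ and $\lambda''$-dominates the same open set. Since $Z''$ is compact, the open set also contains the nearby fibers. A finite partition of unity on $I$ now gives a continuous map $y\mapsto\mu''_y\in\M$ such that $\mu''_y$ $\lambda''$-dominates an open neighborhood of $Z''_y$. We put $Z'_y=\varphi^{\mu''_y}(Z''_y)$ and $\mu_y=\Theta(\mu''_y)$. By Lemma~\ref{dom}(1) and (3) and the compactness of $\M$, the claim holds if $\lambda''$ is large enough.

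Now fix a large $\lambda$, and put $\ep=1/\lambda$. There is $\lambda'\ge\lambda$ with the following property. If $\mu\in\N_\alpha$ $\lambda'$-dominates a compact set $E$, and $B\in\mathcal B_\alpha$, then some deformation $\varphi$ in $B$ satisfies
\begin{equation}\label{move}
\begin{aligned}
\Phi_\lambda(\varphi_t(E)\cap K)&\le\mu(K^\ep)+2\ep\qquad(0\le t\le1),\\
\Phi_\lambda(\varphi_1(E)\cap K)&\le\mu(K^\ep)+2\ep-\gamma
\end{aligned}
\end{equation}
for all closed $K\supset B$. Otherwise we would have counterexamples $(E_j,\mu_j)$ with $\lambda'\to\infty$, the same $\alpha$ and $B$, and $\mu_j\to\mu\in\N_\alpha$. Then $(E_j)\prec\mu$. By \eqref{gain} and Lemma~\ref{dom}(1), a $(B,\ep)$-competitor of least mass would give \eqref{move} for infinitely many $j$.

Take $Z'$ and $\mu_y$ as in the claim, for this $\lambda'$. Cut $I$ into small congruent closed cubes $D$. Let $D^+$ be the part in $I$ of the concentric cube enlarged by the factor $3/2$, and let $E_D=\bigcup_{y\in D^+}Z'_y$. If the cubes are small enough, then for each $D$ one of the measures $\mu_y$, which we call $\mu_D$, $\lambda'$-dominates $E_D$ and satisfies
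\[
\mu_D(K)\le\mu_y(K^\ep)+\ep,\qquad\mu_y(M)\le\mu_D(M)+\ep
\]
for all $y\in D^+$ and all closed $K$. Call $D$ {\em high} if $\mu_D(M)\ge W-3\beta$. By \eqref{tight}, we then have $\mu_D\in\N_{\alpha(D)}$ for some $\alpha(D)$.

We go through the high cubes in order of nondecreasing $r_{\alpha(D)}$, and choose $B_D\in\mathcal B_{\alpha(D)}$ so that $3B_D\cap3B_{D'}=\emptyset$ whenever $D'$ is an earlier cube that touches $D$. This is possible because there are fewer than $3^k$ such cubes, and each excludes at most one ball. Let $\varphi^D$ be the deformation \eqref{move} for $E_D$, $\mu_D$ and $B_D$. Choose a continuous function $t_D:I\to[0,1]$ equal to $1$ on $D$ and to $0$ outside $D^+$.

Given $y$, call a high cube {\em active} if $t_D(y)>0$. Active cubes touch each other, so there are at most $2^k$ of them, and their balls $3B_D$ are disjoint. Let $h_y$ be the composition of the commuting maps $\varphi^D_{t_D(y)}$. Multiplying all the $t_D$ by a common parameter, we see that the sets $h_y(Z'_y)$ form a deformation of $Z$.

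Fix $y$. For each active $D$, choose a closed ball $K_D$ concentric with $B_D$, with radius between $r_{\alpha(D)}$ and $2r_{\alpha(D)}$, such that the shell of half-width $2\ep$ around its boundary has $\mu_y$-measure at most $C\ep$. This is possible by averaging, with $C$ independent of $\lambda$ and $y$. Let $K_0$ be the complement of the corresponding open balls. We use the domination of $Z'_y$ on $K_0$, and \eqref{move} on each $K_D$, to get
\[
\Phi_\lambda(h_y(Z'_y))\le\mu_y(K_0^{2\ep})+\sum_{D\text{ active}}\mu_y(K_D^{2\ep})+C\ep\le\mu_y(M)+C\ep.
\]
If $y$ lies in a high cube, one of the $t_D(y)$ equals $1$, and we can subtract $\gamma$ from the right-hand side. The result is at most $W-\gamma/2+C\ep$. If $y$ lies in a cube that is not high, the right-hand side is at most $W-3\beta+C\ep$. So for all large $\lambda$,
\[
\sup_{y\in I}\Phi_\lambda(h_y(Z'_y))\le W-\beta.
\]
Since $\beta$ does not depend on $\lambda$, this contradicts the definition of $W$.
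\end{proof}

It remains to find a family of positive and finite width. The lower bound is a form of Gromov's non-sharp waist estimate \cite{Gro}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $k=n-d$. Take a smooth triangulation of $M$, and a map $f:M\to I$ which is affine of rank $k$ on each $n$-simplex; generic values at the vertices will do. Put $Z_y=f^{-1}(y)$. The numbers $\H^d(Z_y)$ are bounded, so $W(Z)<+\infty$ by Lemma~\ref{content}(1).

Suppose that $W(Z)=0$. Given $a>0$, there is then a homotopy $h$ as above with $\Phi_1(h(1,y,Z_y))<a$ for all $y$. Fix a smooth map $u:M\to S^n$ of degree $1$ modulo $2$, and put $H(x)=u(h(1,f(x),x))$. This map is homotopic to $u$, and so it is not null-homotopic.

By Lemma~\ref{content}(1), each set $H(Z_y)$ is covered by open balls with $\sum r_i^d\le Ca$. Take the barycentric subdivision of a fine cubical grid of $I$. By compactness, the same covering property holds for $H(f^{-1}(\tau))$, for each $k$-simplex $\tau$. Each $\tau$ meets at most $N$ others, where $N$ depends only on $k$.

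For each vertex $v$, choose $p_v\in S^n$ uniformly and independently at random. The points attached to the vertices of $\tau$ almost surely span a uniformly distributed great $k$-sphere. Since $n-k=d$, this sphere meets $H(f^{-1}(\tau))$ with probability at most $Ca$. This event is independent of the collection of those for the simplices disjoint from $\tau$. If $Ca\le1/(4N)$, the Lov\'asz local lemma \cite{EL} says that with positive probability none of these events occurs.

We fix such a choice, interpolate the $p_v$ linearly on each simplex, and normalize. This gives a continuous map $p:I\to S^n$ with $p(f(x))\ne H(x)$ for all $x$. Thus $H$ is homotopic to $-p\circ f$, which is null-homotopic because $I$ is contractible. This contradiction shows that $W(Z)>0$, and Theorem~\ref{minmax} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{All74} W. K. Allard, {\em A characterization of the area integrand}, Symposia Math. 14 (1974).

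\bibitem{All83} W. K. Allard, {\em An a priori estimate for the oscillation of the normal to a hypersurface whose first and second variation with respect to an elliptic integrand is controlled}, Invent. Math. 73 (1983).

\bibitem{All86} W. K. Allard, {\em An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled}, Proc. Sympos. Pure Math. 44 (1986).

\bibitem{Alm} F. J. Almgren, Jr., {\em The theory of varifolds}, mimeographed notes, Princeton, 1965.

\bibitem{DS} G. David and S. Semmes, {\em Uniform rectifiability and quasiminimizing sets of arbitrary codimension}, Mem. Amer. Math. Soc. 144 (2000).

\bibitem{DD} G. De Philippis and A. De Rosa, {\em The anisotropic min-max theory: existence of anisotropic minimal and CMC surfaces}, Comm. Pure Appl. Math. 77 (2024).

\bibitem{DDG} G. De Philippis, A. De Rosa and F. Ghiraldin, {\em Rectifiability of varifolds with locally bounded first variation with respect to anisotropic surface energies}, Comm. Pure Appl. Math. 71 (2018).

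\bibitem{DDG2} G. De Philippis, A. De Rosa and F. Ghiraldin, {\em Existence results for minimizers of parametric elliptic functionals}, J. Geom. Anal. 30 (2020).

\bibitem{DDL} G. De Philippis, A. De Rosa and Y. Li, {\em Existence and regularity of min-max anisotropic minimal hypersurfaces}, preprint, 2024.

\bibitem{DP} G. De Philippis and A. Pigati, {\em Michael--Simon inequality for anisotropic energies close to the area via multilinear Kakeya-type bounds}, preprint.

\bibitem{DR} A. De Rosa, {\em Minimization of anisotropic energies in classes of rectifiable varifolds}, SIAM J. Math. Anal. 50 (2018).

\bibitem{DK} A. De Rosa and S. Kolasi\'nski, {\em Equivalence of the ellipticity conditions for geometric variational problems}, Comm. Pure Appl. Math. 73 (2020).

\bibitem{DT} A. De Rosa and R. Tione, {\em Regularity for graphs with bounded anisotropic mean curvature}, Invent. Math. 230 (2022).

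\bibitem{EL} P. Erd\H{}os and L. Lov\'asz, {\em Problems and results on 3-chromatic hypergraphs and some related questions}, in Infinite and finite sets, North-Holland, 1975.

\bibitem{Fang} Y. Fang, {\em Existence of minimizers for the Reifenberg Plateau problem}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 16 (2016); arXiv:1310.4690.

\bibitem{Fed} H. Federer, {\em Geometric measure theory}, Springer, 1969.

\bibitem{FF} H. Federer and W. Fleming, {\em Normal and integral currents}, Ann. of Math. 72 (1960).

\bibitem{Feu} V. Feuvrier, {\em Condensation of polyhedric structures onto soap films}, arXiv:0906.3505.

\bibitem{Gau} M. Gaudet, {\em Alexandrov's theorem for integral varifolds and applications to geometric inequalities}, arXiv:2609.20628.

\bibitem{Gro} M. Gromov, {\em Filling Riemannian manifolds}, J. Differential Geom. 18 (1983).

\bibitem{Pitts} J. T. Pitts, {\em Existence and regularity of minimal surfaces on Riemannian manifolds}, Princeton University Press, 1981.

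\end{thebibliography}
\end{document}
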